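\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ND}{\mathcal{N}}
\newcommand{\Ind}{\mathbf{1}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Strong Gaussian Approximation with a Bounded Remainder}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $S$ be a random walk in $\R^p$ whose standardized step $\xi$ has an exponential moment. We construct one Gaussian walk $G$ such that $S_k=G_k+Q_k+O(1)$ at every time $k$. Here $Q_k$ is an \emph{explicit} quadratic form in the Gaussian steps. The remainder has exponential tails, on a scale that is free of $k$ and nearly optimal in $p$. We then show that the smallest mean square error over the first $n$ times, among all couplings, is
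$\|\E\xi^{\otimes3}\|_{\HS}^2\log n/(12\sqrt3\,\pi)+O(1)$.
In particular, a Gaussian walk can follow $S$ with bounded mean square error if and only if the third moments of $\xi$ vanish. We also find the limit law of the optimal error.
\end{abstract}

\section{Introduction}

A strong Gaussian approximation puts the sums $S_k=\xi_1+\dots+\xi_k$ of i.i.d.\ standardized vectors in $\R^p$ on one probability space with the sums $G_k=\gamma_1+\dots+\gamma_k$ of independent standard Gaussian vectors. The classical results treat all times at once. Under an exponential moment condition, Koml\'os, Major and Tusn\'ady \cite{KMT} for $p=1$, and Zaitsev \cite{Zai98,Zai13} for all $p$, constructed couplings with
\begin{equation}\label{kmt}
\P\Big(\max_{k\le n}|S_k-G_k|>C_1\log n+C_2t\Big)\le e^{-t},\qquad n\ge2 .
\end{equation}

Much more is known about a single time. Buzun, Shvetsov and Dylov \cite{BSD} gave up the maximum in order to reduce the large power of $p$ in $C_1$. By optimal transport they obtained an error of order $p^{3/2}$, up to logarithms, for sub-Gaussian summands. The sharp mean square bound is due to Fang, Su, Wang and Wang \cite{FSWW}:
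\begin{equation}\label{onetime}
\min_{\text{couplings}}\E|S_n-G_n|^2\le 32\,\E|\xi_1|^4 .
\end{equation}
Here the error does not grow with $n$, but the coupling changes with $n$.

The logarithm cannot be removed from \eqref{kmt} \cite{Bartfai}. That obstruction comes from a few exceptional times, and it says nothing about the error at a given time. Can one Gaussian walk achieve the bounded error \eqref{onetime} at all times? If it cannot, how large is the smallest error, and what does it consist of?

In this paper we answer these questions. Put $T(x,y)=\E[\xi_1\ip{\xi_1}{x}\ip{\xi_1}{y}]$. We prove the pathwise expansion
\[
S_k=G_k+\frac1{2\sqrt3\,\pi}\sum_{1\le s<t\le2k}\frac{2k-s-t}{(k-s)^2+(k-t)^2+(s-t)^2}\,T(\gamma_s,\gamma_t)+O(1),
\]
whose remainder has exponential tails uniformly in $k$. We also prove that no coupling does better:
\[
\min_{\text{couplings}}\ \frac1n\sum_{k=1}^n\E|S_k-G_k|^2=\frac{\|\E\xi_1^{\otimes3}\|_{\HS}^2}{12\sqrt3\,\pi}\,\log n+O(1).
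\]
No smoothness is assumed, so lattice walks are included. For a symmetric walk the quadratic term vanishes, and the logarithm in \eqref{kmt} is only the price of a union bound.

\paragraph*{Related work.}
Einmahl \cite{Einmahl} extended the dyadic scheme of \cite{KMT} to vectors before Zaitsev's work. Versions based on Stein's method appear in \cite{Chatterjee,BG,YA}, and a dimension-free maximal bound under four moments appears in \cite{FSWW}. The pathwise bounds in these papers grow with $n$. This is also the case in \cite{BG}, where the third moment is assumed to vanish.

For one sum, \eqref{onetime} follows the work in \cite{Zhai,EMZ,Bonis}. Rio \cite{Rio} and Bobkov \cite{Bobkov} related the transport cost of one real sum to its Edgeworth expansion, and Davie \cite{Davie} used polynomial corrections of Gaussian vectors in couplings. Laha and Austern \cite{LA} obtain faster couplings of a single statistic with zero third moment. Barbour \cite{Barbour} expanded expectations of smooth functionals of the path. We know of no earlier pathwise expansion with a bounded remainder, and of no earlier evaluation of the minimum above.

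Several of our tools are borrowed. Lemma~\ref{onestep} is a form of F\"ollmer's time reversal \cite{Follmer,Lehec}, which was applied to a single sum in \cite{EMZ,FSWW}. We apply it to one summand at a time, in the manner of Lindeberg. Bessel's inequality saves powers of $p$, as it does in \cite{FSWW}. For flows on Gaussian space see \cite{Cruzeiro}. The reduction of a transport problem to a Poisson equation follows the work on planar matching by Caracciolo, Lucibello, Parisi and Sicuro \cite{CLPS} and by Ambrosio, Stra and Trevisan \cite{AST}.

\section{Main result}

Let $\xi,\xi_1,\xi_2,\dots$ be i.i.d.\ vectors in $\R^p$ such that, for some $R\ge2$,
\begin{equation}\label{ass}
\E\xi=0,\qquad \E\xi\xi^\top=I,\qquad \E e^{|\xi|/R}\le2 .
\end{equation}
Here $|\cdot|$ is the Euclidean norm, and we write $\|Y\|_L=(\E|Y|^L)^{1/L}$. A \emph{coupling} is a joint law of $(\xi_i)_{i\ge1}$ and an i.i.d.\ $\ND(0,I)$ sequence $(\gamma_i)_{i\ge1}$. Put
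\[
\tau=\|\E\xi^{\otimes3}\|_{\HS},\qquad K=R^2\log R,\qquad c_*=\frac1{12\sqrt3\,\pi}.
\]
Define $\delta(k,s,t)^2=(k-s)^2+(k-t)^2+(s-t)^2$ and
\begin{equation}\label{Qdef}
a(k,s,t)=3c_*\,\partial_k\log\delta=3c_*\frac{2k-s-t}{\delta(k,s,t)^2},\qquad
Q_k=\sum_{\substack{1\le s,t\le2k\\ s\ne t}}a(k,s,t)\,T(\gamma_s,\gamma_t).
\end{equation}
Outside Section~\ref{sec:dist}, the constants $C,c$ and those in $O(\cdot)$ are absolute.

\begin{theorem}\label{main}
Under \eqref{ass} there is a coupling such that, for all $k\ge1$ and $L\ge2$,
\[
\|S_k-G_k-Q_k\|_L\le CKL .
\]
Moreover, $\E|Q_k|^2=\tau^2(c_*\log k+O(1))$ and $\|Q_k\|_L\le C\tau(\sqrt{L\log 2k}+L)$.
\end{theorem}

Define the Wasserstein distance between the two paths by
\[
W_L^L(n)=\min_{\text{couplings}}\frac1n\sum_{k=1}^n\E|S_k-G_k|^L .
\]
The next theorem evaluates $W_2^2(n)$. It also shows that every optimal coupling obeys the same expansion in mean square.

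\begin{theorem}\label{cost}
Assume \eqref{ass}. For any $n\ge1$ and any coupling, put $\Delta^2=\frac1n\sum_{k\le n}\E|S_k-G_k-Q_k|^2$. Then
\[
\tfrac12\Delta^2-C\tau^2\log R\ \le\ \frac1n\sum_{k=1}^n\E|S_k-G_k|^2-c_*\tau^2\log n\ \le\ 2\Delta^2+C\tau^2\log R .
\]
Consequently,
\[
-C\tau^2\log R\ \le\ W_2^2(n)-\frac{\tau^2}{12\sqrt3\,\pi}\log n\ \le\ CK^2 .
\]
\end{theorem}

The two theorems immediately give the following criterion.

\begin{corollary}\label{iff}
Under \eqref{ass}, a coupling with $\sup_k\E|S_k-G_k|^2<\infty$ exists if and only if $\E\xi^{\otimes3}=0$. In that case there is a coupling with $\sup_k\E\exp(c|S_k-G_k|/K)\le2$.
\end{corollary}

Let $u_1,\dots,u_p$ be the standard basis and $\Gamma=\sum_{i,j}T(u_i,u_j)T(u_i,u_j)^\top$, so that $\operatorname{tr}\Gamma=\tau^2$. Let $\varkappa$ be uniform on $\{1,\dots,n\}$ and independent of both walks.

\begin{theorem}\label{law}
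Fix a law satisfying \eqref{ass} with $\tau>0$, and let $n\to\infty$. The couplings below may depend on $n$.
\begin{enumerate}
\item[(a)] If $\E|S_\varkappa-G_\varkappa|^2\sim W_2^2(n)$, then $(S_\varkappa-G_\varkappa)/\sqrt{\log n}\Rightarrow\ND(0,c_*\Gamma)$.
\item[(b)] Let $p=1$. If $\E|S_\varkappa-G_\varkappa|^2=O(\log n)$, then every limit law of $(S_\varkappa-G_\varkappa)/\sqrt{\log n}$ dominates $\ND(0,c_*\tau^2)$ in the convex order. For every $L\ge2$,
\[
W_L(n)\sim\|\gamma_1\|_L\;|\E\xi^3|\,\sqrt{c_*\log n}.
\]
\end{enumerate}
\end{theorem}

\noindent\emph{Summary of the proof:}
\begin{itemize}
\item A summand followed by a Brownian motion can be turned into a Brownian motion by subtracting a correction. At distance $t$ the correction is a quadratic form of size $1/t$, plus a term of size $t^{-3/2}$. We repeat this for every summand. The terms of the second kind are summable, which gives an expansion with a bounded remainder (Theorem~\ref{first}).
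\item The kernel of that expansion is a vector field in $\R^3$ with sources on the diagonal. The kernel in \eqref{Qdef} is the electrostatic field of the charged diagonal. Their difference generates a flow that preserves the Gaussian measure and converts one expansion into the other.
\item The electrostatic potential defines a cubic polynomial of the steps. Its expectations under the two walks are known, and they determine the correlation of $S_k-G_k$ with $Q_k$ under any coupling.
\end{itemize}

\begin{remark}
Theorem~\ref{main} contains \eqref{kmt}, with $C_1=C_2=CK$: use Markov's inequality with $L=2+\log n+t$ and sum over $k$. The sub-Gaussian condition of \cite{BSD} with parameter $\nu_0$ allows $R=C\nu_0\sqrt p$. For fixed $\nu_0$, the scale $K$ is then of order $p\log 2p$.
\end{remark}

\begin{remark}
The remainder is bounded at each time. Its maximum over $k\le n$ may be of order $\log n$, as \cite{Bartfai} shows. For a general covariance $\Sigma$ the theorems apply to $\Sigma^{-1/2}\xi$, so the exact constant refers to the norm $|\Sigma^{-1/2}\cdot|$. We do not determine the constant for $W_L(n)$ when $L>2$ and $p>1$.
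\end{remark}

\section{Approximation in probability}

Condition \eqref{ass} gives $p\le2R^2$, $\|\xi\|_L\le CRL$ and $\|\gamma_1\|_L\le CR\sqrt L$. The coordinates of $\xi$ are orthonormal, so Bessel's inequality gives
\begin{equation}\label{bessel}
|\E[\xi f(\xi)]|^2\le\E f(\xi)^2
\end{equation}
for scalar $f$. In particular $\tau^2\le\E|\xi|^4\le CR^4$. Also $|T(x,y)|\le\tau|x||y|$.

Fix a smooth $\chi:[0,\infty)\to[0,1]$ that equals $1$ on $[0,1/2]$ and $0$ on $[1,\infty)$. For a given $L\ge2$ put
\begin{equation}\label{omega}
\omega(r)=\min\{1,\,KR(L/r)^{1/4}\},\qquad\text{so that}\qquad\int_L^\infty\omega(r)\frac{dr}r\le C\log R .
\end{equation}

\subsection{Quadratic forms}

For a symmetric kernel $A\in L^2(\R_+^2)$ and a standard Brownian motion $B$ in $\R^p$, let
\[
Q[A]=\iint A(x,y)\,T(dB_x,dB_y)
\]
be the double Wiener--It\^o integral. We identify a matrix $(A(s,t))_{s,t\ge1}$ with the kernel equal to $A(s,t)$ on the cell $(s-1,s]\times(t-1,t]$. In that case $Q[A]$ is the value, at the unit increments of $B$, of
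\[
Q[A](x)=\sum_{s,t}A(s,t)\big(T(x_s,x_t)-\Ind_{s=t}\bar T\big),\qquad\bar T=\E[\xi|\xi|^2].
\]
Thus $Q_k=Q[A_k^\circ](\gamma)$, where $A^\circ_k$ is the matrix of coefficients in \eqref{Qdef}. Put
\[
\rho_k(x,y)=1+|x-k|+|y-k|,\qquad w_{k,r}=\min\{\rho_k^{-1},\,r\rho_k^{-2}\},\quad r\ge1 .
\]

\begin{lemma}\label{hw}
The covariance of $Q[A]$ is $2\|A\|_{\HS}^2\Gamma$, and for $L\ge2$
\[
\|Q[A]\|_L\le C\tau\big(\sqrt L\,\|A\|_{\HS}+L\|A\|_{\op}\big)\le C\tau L\|A\|_{\HS}.
\]
If $|A|\le C/\rho_k$, then $\|A\|_{\op}\le C$. If $|A|\le Cw_{k,r}$, then $\|Q[A]\|_L\le C\tau(\sqrt{L\log2r}+L)$.
\end{lemma}

\begin{proof}
The $j$-th coordinate of $Q[A]$ has the law of $\sum_i\lambda_i(N_i^2-1)$, with independent standard normal $N_i$. The $\lambda_i$ are the eigenvalues of $A\otimes T_j$, where $T_j=\E[\ip{\xi}{u_j}\xi\xi^\top]$. Bernstein's inequality bounds the $L$-th norm of this coordinate by $C\|T_j\|_{\HS}(\sqrt L\|A\|_{\HS}+L\|A\|_{\op})$. Now sum the squares over $j$ by Minkowski's inequality. The covariance is given by the It\^o isometry. The bound on $\|A\|_{\op}$ is Hilbert's inequality, and $\|w_{k,r}\|_{\HS}^2\le C\log2r$.
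\end{proof}

Call a family of symmetric matrices $(A_k)_{k\ge0}$ \emph{regular} if $A_0=0$, $|A_k|\le C/\rho_k$, and $A_k(s,t)$ changes by at most $C/\rho_k(s,t)^2$ when one of $k,s,t$ is increased by one. For $r=|k-l|\ge1$, considering the cases $\rho_k\ge4r$ and $\rho_k<4r$ gives
\begin{equation}\label{incr}
|A_k-A_l|\le C(w_{k,r}+w_{l,r}).
\end{equation}
Taking $l=0$, we get
\begin{equation}\label{far}
\|A_k\Ind_{\max(s,t)>2k}\|_{\HS}\le C .
\end{equation}

We need two regular families. For integers $j\ge0$ put
\[
f_j(k,x,y)=\frac{k-j}{6(\max(k,x,y)-j)^3}\,\Ind\{j<\min(k,x,y)\}.
\]
Let $A_k^\flat(s,t)$ and $A^*_k(s,t)$ be the integrals over the cell $(s,t)$ of, respectively,
\[
\sum_{j\ge0}f_j(k,x,y)\qquad\text{and}\qquad\sum_{\pm,\pm}a(k,\pm x,\pm y).
\]

\begin{lemma}\label{kernels}
Both families are regular. For each of them, the numbers $b_{ist}=A_i(s,t)-A_{i-1}(s,t)$ satisfy
\begin{equation}\label{gauss}
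b_{ist}+b_{sit}+b_{tis}=\tfrac12\Ind_{i=s=t}.
\end{equation}
Moreover, $\|A_k^*-A_k^\circ\|_{\HS}\le C$, and for $2\le r_0\le r_1$
\begin{equation}\label{energy}
2\sum_{(s,t)\in\mathbb Z^2:\ r_0\le\rho_k(s,t)\le r_1}a(k,s,t)^2=c_*\log(r_1/r_0)+O(1).
\end{equation}
\end{lemma}

\begin{proof}
Put $d=\max(k,x,y)-j$. On the octant $\{j<\min(k,x,y)\}$ we have
\begin{equation}\label{fj}
|f_j|\le d^{-2},\qquad|\nabla f_j|\le Cd^{-3},\qquad d\ge\rho_k(x,y)/3\ \text{ for integer }k .
\end{equation}
A unit change of the arguments adds or removes at most one index $j$. Summing over $j$ shows that $A^\flat$ is regular. It also shows that $\sum_jf_j(k,\cdot,\cdot)$ differs from the step kernel $A_k^\flat$ by at most $C\rho_k^{-2}$.

Next, $|a|\le C/\delta$ and $|\nabla a|\le C/\delta^2$. For $k,x,y\ge0$ we have $\delta(k,\pm x,\pm y)\ge c(|x-k|+|y-k|)$, and the singularity is integrable in $(x,y)$. At $k=0$ the four terms cancel. Hence $A^*$ is regular.

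On $[1,2k]^2$ the three reflected terms are $O(1/k)$, and averaging over a cell changes the main term by $O(\rho_k^{-2})$. The diagonal entries have bounded $\ell^2$ norm. Together with \eqref{far}, this gives $\|A^*_k-A^\circ_k\|_{\HS}\le C$.

Suppose that $A_k$ is obtained from a function $\alpha(k,x,y)$ by integration over cells. Then the left side of \eqref{gauss} is the flux of the field
\[
\big(\alpha(v_1,v_2,v_3),\ \alpha(v_2,v_1,v_3),\ \alpha(v_3,v_1,v_2)\big)
\]
out of the unit cube with upper corner $(i,s,t)$.

For $\alpha=f_j$ this field is $z/(6|z|_\infty^3)$ on the octant $z=v-(j,j,j)>0$, and it is zero elsewhere. It is tangent to the faces of the octant, and it has zero divergence by homogeneity. Its flux is therefore $3\cdot\frac16$ for the cube at the apex and zero for every other cube.

For $A^*$ the field is $3c_*\nabla\sum_{\pm,\pm}\log\delta(v_1,\pm v_2,\pm v_3)$, because this sum is symmetric in $v_1,v_2,v_3$. The function $\delta$ is $\sqrt3$ times the distance to the diagonal. So $\nabla\log\delta$ has zero divergence off the diagonal and emits flux $2\pi$ per unit length of it. The reflected diagonals meet the closed positive octant only at the origin. The corners of a cube contribute nothing, since the flux through a sphere of radius $\epsilon$ around a corner is $O(\epsilon)$. A diagonal cube therefore has flux $3c_*\cdot2\pi\sqrt3=\frac12$, and every other cube has flux zero.

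Finally, put $x=(s+t-2k)/\sqrt2$ and $y=\sqrt{3/2}\,(s-t)$. Then $a^2=18c_*^2x^2/(x^2+y^2)^2$ and $ds\,dt=dx\,dy/\sqrt3$. Replacing the sum in \eqref{energy} by the integral over the annulus with radii $r_0,r_1$ costs $O(1)$. The coefficient of the logarithm is $36\pi c_*^2/\sqrt3=c_*$.
\end{proof}

Lemma~\ref{hw} and \eqref{energy} prove the two statements about $Q_k$ in Theorem~\ref{main}. The next lemma shows that a regular quadratic form takes nearly the same value on two nearby Gaussian walks.

\begin{lemma}\label{stab}
Let each of $g,g'$ be a sequence of $n$ independent $\ND(0,I)$ vectors, with any joint law. Put $e_s=\sum_{i\le s}(g_i-g_i')$, and suppose that
\[
\|e_s-e_t\|_L\le CKL^{3/4}|s-t|^{1/4}\qquad(0\le s,t\le n,\ L\ge2).
\]
If $(A_k)$ is a regular family restricted to $[1,n]^2$, then $\|Q[A_k](g)-Q[A_k](g')\|_L\le CKL$ for all $k\le n$ and $L\ge2$.
\end{lemma}

\begin{proof}
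Write $A_k=A_k\chi(\rho_k/L)+\sum_rA^r$, where $r=2L,4L,\dots$ and $A^r=A_k[\chi(\rho_k/r)-\chi(2\rho_k/r)]$. By Lemma~\ref{hw}, each of these pieces contributes at most $C\tau L$.

For a second bound, set $A^r(0,\cdot)=A^r(n+1,\cdot)=0$ and sum by parts:
\begin{equation}\label{abel}
Q[A^r](g)-Q[A^r](g')=\sum_{s=0}^nT\Big(e_s-e_k,\ \sum_t\big(A^r(s,t)-A^r(s+1,t)\big)(g_t+g_t')\Big).
\end{equation}
Only indices with $|s-k|\le r$ contribute. The coefficients of the inner sum have $\ell^2$ norm $O(r^{-3/2})$, or $O(r^{-1/2})$ when $s\in\{0,n\}$. By H\"older's inequality, the $L$-th norm of \eqref{abel} is at most $C\tau\cdot KL^{3/4}r^{1/4}\cdot R\sqrt L\,r^{-1/2}$.

Hence $A^r$ contributes at most $C\tau L\,\omega(r)$. Sum over $r$, using \eqref{omega} and $\tau\le CR^2$.
\end{proof}

\subsection{Replacement of one summand}

Let $B$ be a Brownian motion independent of $\xi$. For $u,t\ge1$ put
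\[
Z_u=\xi+B_{u-1},\qquad h_u=\E[\xi\mid Z_u]-\frac{Z_u}u,\qquad D_t=t\int_t^\infty\frac{h_u}{u(u-1)}\,du .
\]
The integral converges, since $\E|h_u|^2\le\E|\xi-Z_u/u|^2=p(u-1)/u$.

\begin{lemma}\label{onestep}
The process $(Z_t-D_t)_{t\ge1}$ has the law of a standard Brownian motion restricted to $[1,\infty)$.
\end{lemma}

\begin{proof}
Let $\mathcal F_u=\sigma(Z_v:v\ge u)$, so that $\E[\xi\mid\mathcal F_u]=\E[\xi\mid Z_u]$. Given $\xi$ and $\mathcal F_u$, the process $Z$ on $[1,u]$ is a Brownian bridge from $\xi$ to $Z_u$. Hence, for $1\le t<u$,
\[
\E\Big[\frac{Z_t}t-\frac{Z_u}u\,\Big|\,\mathcal F_u\Big]=\frac{u-t}{t(u-1)}\,h_u,\qquad
\E[h_t\mid\mathcal F_u]=\frac{u(t-1)}{t(u-1)}\,h_u .
\]
By the second identity, $\E[\int_t^uh_v\,dv/(v(v-1))\mid\mathcal F_u]$ equals the right side of the first. So $M_t=(Z_t-D_t)/t$ is a continuous reverse martingale, and it tends to $0$ as $t\to\infty$. Its quadratic variation over $[t,\infty)$ is that of $Z_t/t$, namely $I/t$. By L\'evy's theorem, $(M_{1/v})_{0<v\le1}$ is a Brownian motion. Time inversion finishes the proof.
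\end{proof}

To discard rare events we use the norm
\[
\|Y\|_{[L]}=\inf\{\|Y'\|_L+e^L\|Y''\|_1:\ Y=Y'+Y''\}\le\|Y\|_L .
\]
Markov's inequality gives $\P(|Y|>4\|Y\|_{[L]})\le2e^{-L}$. Integrating this tail bound shows that, for $0\le\beta\le1$,
\begin{equation}\label{convert}
\|Y\|_{[L]}\le ML^\beta\ \text{ for all }L\ge2\quad\Longrightarrow\quad\|Y\|_L\le CML^\beta\ \text{ for all }L\ge2 .
\end{equation}
Put $H_s(y)=T(y,y)-s\bar T$. Then $H_s(B_s)=Q[\Ind_{[0,s]^2}]$, so $\|H_s(B_s)\|_L\le C\tau Ls$.

\begin{lemma}\label{post}
There is an absolute constant $C_0\ge2$ such that, for $L\ge2$ and $s\ge C_0KL$,
\[
\Big\|h_{s+1}-\frac{H_s(B_s)}{2s^2}\Big\|_{[L]}\le C\Big(\frac{LR^2}s\Big)^{3/2}.
\]
\end{lemma}

\begin{proof}
Put $\varepsilon=(LR^2/s)^{1/2}\le1$ and $Z=\xi+B_s$, and define
\[
\ell(x,z)=\frac{\ip xz}s-\frac{|x|^2}{2s},\qquad\mathcal G=\Big\{(x,z):\ell(x,z)\le2+\frac{|x|}{4R}\Big\}.
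\]
Since $\ell(\xi,Z)=\ip\xi{B_s}/s+|\xi|^2/(2s)$, the event $\mathcal B=\{(\xi,Z)\notin\mathcal G\}$ requires $\ip\xi{B_s}>s|\xi|/(8R)$ or $|\xi|>s/(4R)$. Thus $\P(\mathcal B)\le Ce^{-cs/R^2}$. For large $C_0$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{bad}
e^L\,\E[(1+|\xi|)\Ind_{\mathcal B}]\le CRe^{L-cs/R^2}\le C\varepsilon^3 .
\end{equation}

Let $\xi'$ be an independent copy of $\xi$, and let $\E'$ integrate over $\xi'$ only. Write
\[
\ell=\ell(\xi',Z),\quad\mathcal E=e^\ell\,\Ind_{\mathcal G}(\xi',Z),\quad\Lambda=\E'e^\ell,\quad\Lambda_0=\E'\mathcal E,\quad N=\E'[\xi'\mathcal E].
\]
Jensen's inequality gives $\Lambda\ge e^{-p/(2s)}\ge e^{-1}$. By Bayes' formula,
\begin{equation}\label{bayes}
\E[\xi\mid Z]=\frac N\Lambda+\E[\xi\Ind_{\mathcal B}\mid Z],\qquad
\frac1\Lambda-1=\frac{1-\Lambda_0}\Lambda-\P(\mathcal B\mid Z).
\end{equation}

Put
\[
b=\frac{\ip{\xi'}{B_s}}s,\qquad\zeta=|b|+\Big(\frac{|\xi'|(|\xi'|+|\xi|)}s\Big)^{1/2},\qquad\Theta=(\E'\zeta^{12})^{1/12}.
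\]
Then $|\ell-b|\le\zeta^2$. Given $\xi'$, the variable $b$ is normal with variance $|\xi'|^2/s$. So Minkowski's integral inequality gives $\|\Theta\|_{6L}\le C\varepsilon$. We claim that
\[
\big|\mathcal E-(1+\ell+b^2/2)\big|\le C\zeta^3e^{|\xi'|/(4R)} .
\]
If $\zeta\le1$, then $(\xi',Z)\in\mathcal G$ and this is Taylor's formula. If $\zeta>1$, each term obeys the bound separately.

By H\"older's inequality and \eqref{ass}, the left side has $L^2(\E')$ norm at most $C\Theta^3$. Also $\E'\mathcal E^2\le C$ and $\E'b=0$. With \eqref{bessel} we obtain
\[
|\Lambda_0-1|\le C\Theta^2,\qquad|N|\le C\min(\Theta,1),\qquad
\Big|N-\frac Zs-\frac{H_s(B_s)}{2s^2}\Big|\le C\Theta^3 .
\]
The last bound uses the identity $\E'[\xi'(1+\ell+b^2/2)]=Z/s+H_s(B_s)/(2s^2)$. Substituting in \eqref{bayes} gives
\[
\Big|h_{s+1}-\frac{H_s(B_s)}{2s^2}\Big|\le C\Theta^3+\frac{|Z|}{s^2}+C\,\E[(1+|\xi|)\Ind_{\mathcal B}\mid Z].
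\]
The first two terms have $L$-th norm $O(\varepsilon^3)$, and \eqref{bad} handles the third.
\end{proof}

\subsection{Replacement of all summands}

\begin{theorem}\label{first}
For every $n$ one can couple $\xi_1,\dots,\xi_n$ with a Brownian motion $B$ so that
\[
\|S_k-B_k-Q[A_k^\flat]\|_L\le CKL\qquad(k\le n,\ L\ge2).
\]
\end{theorem}

\begin{proof}
Start with a Brownian motion $B^n$ independent of the summands. For $j=n-1,\dots,0$, apply Lemma~\ref{onestep} to the independent pair $(\xi_{j+1},B^{j+1})$. This gives processes $h^j$, $D^j$ and
\[
B^j_t=\xi_{j+1}+B^{j+1}_{t-1}-D^j_t,\qquad t\ge1 .
\]
Complete $B^j$ on $[0,1]$ with a fresh Brownian bridge. Then $B^j$ is a Brownian motion independent of $\xi_1,\dots,\xi_j$, so the recursion can continue.

Put $B=B^0$ and $V^k_s=B^k_s-(B_{k+s}-B_k)$. Telescoping gives
\begin{equation}\label{tele}
S_k-B_k+V_s^k=\sum_{j=0}^{k-1}D^j_{k+s-j},\qquad s\ge0 .
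\end{equation}
The coupling does not depend on $L$. In the estimates we fix $L\ge2$ and put $m=C_0KL$.

\emph{Step 1: the Brownian motions stay close.} We show that
\begin{equation}\label{apriori}
\|V_s^k\|_L\le CKL^{3/4}s^{1/4}.
\end{equation}
As a difference of two $\ND(0,sI)$ vectors, $V^k_s$ has $L$-th norm at most $CR\sqrt{Ls}$. This proves \eqref{apriori} for $s\le m$, and it gives $\|V^k_m\|_L\le CKL$.

For $t\ge m+1$, Lemma~\ref{post} gives $\|h^j_t\|_{[L]}+\|D^j_t\|_{[L]}\le CLR^2/t$. So the derivative $\frac d{dt}D_t^j=D_t^j/t-h_t^j/(t-1)$ has norm at most $CLR^2/t^2$. For $s>m$, identity \eqref{tele} now gives
\[
\|V_s^k-V_m^k\|_{[L]}\le CLR^2\sum_{l\ge1}\Big(\frac1{m+l}-\frac1{s+l}\Big)\le CLR^2\log\frac sm\le CKL^{3/4}s^{1/4}.
\]
Thus \eqref{apriori} holds in the norm $\|\cdot\|_{[L]}$ for all $L$ and $s$, and \eqref{convert} completes the step.

\emph{Step 2: each correction is almost a quadratic form in $B$.} H\"older's inequality and \eqref{apriori}, together with the bound $C\tau Ls$ on each term, give
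\[
\|H_s(B_s^k)-H_s(B_{k+s}-B_k)\|_L\le C\tau Ls\,\omega(s).
\]
By Lemma~\ref{hw},
\[
\|H_{u-1}(B_{j+u}-B_{j+1})-H_u(B_{j+u}-B_j)\|_L\le C\tau L\sqrt u .
\]
Combine these two bounds with Lemma~\ref{post}. For $u\ge m+1$, both $u^{-1/2}$ and $(LR^2/u)^{1/2}$ are at most $\omega(u)$. Hence
\[
\Big\|\frac u{u-1}h_u^j-\frac{H_u(B_{j+u}-B_j)}{2u^2}\Big\|_{[L]}\le\frac{CLR^2\omega(u)}u .
\]
Integrating the kernels shows that
\[
t\int_t^\infty\frac{H_u(B_{j+u}-B_j)}{2u^4}\,du=Q[f_j(j+t,\cdot,\cdot)].
\]
Therefore $\|D_t^j-Q[f_j(j+t,\cdot,\cdot)]\|_{[L]}\le CLR^2\omega(t)/t$ for $t\ge m+1$.

\emph{Step 3: summation.} Use \eqref{tele} with $s=m$. By Step 2 and \eqref{omega},
\[
\Big\|S_k-B_k-Q\Big[\sum_{j<k}f_j(k+m,\cdot,\cdot)\Big]\Big\|_{[L]}\le CKL .
\]
By \eqref{fj}, replacing $k+m$ by $k$ changes $f_j$ by at most $C\min(d^{-2},md^{-3})$. So the kernel above differs from $A_k^\flat$ by at most $Cw_{k,m}$. By Lemma~\ref{hw}, this difference contributes at most $C\tau(\sqrt{L\log 2m}+L)\le CKL$. Finally, apply \eqref{convert}.
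\end{proof}

\subsection{Change of the Gaussian walk}

\begin{proof}[Proof of Theorem~\ref{main}]
Fix $n$ and restrict all matrices to $[1,n]^2$. Put $E_k=A_k^\flat-A_k^*$ and $b_{ist}=E_i(s,t)-E_{i-1}(s,t)$. By \eqref{gauss}, $b_{ist}+b_{sit}+b_{tis}=0$.

Consider the vector field $v_i(x)=Q[E_i-E_{i-1}](x)$, $i\le n$, on $(\R^p)^n$. The cubic part of $\ip x{v(x)}$ vanishes, because $\ip{x_i}{T(x_s,x_t)}$ is symmetric in $i,s,t$. Since $b_{iss}=-2b_{ssi}$, we get
\[
\ip x{v(x)}=-\sum_{i,s}b_{iss}\ip{\bar T}{x_i}=2\sum_{i,s}b_{ssi}\ip{\bar T}{x_i}=\operatorname{div}v(x).
\]
The left side grows at most linearly, so the flow of $v$ exists for all times. The identity also says that $\operatorname{div}(v\,e^{-|x|^2/2})=0$. Hence the flow preserves the standard Gaussian measure.

Let $g^\theta$, $0\le\theta\le1$, be the trajectory that starts at the first $n$ increments of the Brownian motion in Theorem~\ref{first}. Its partial sums satisfy
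\[
G_k^\theta=B_k+\int_0^\theta Q[E_k](g^{\theta'})\,d\theta' .
\]
Any two points of the trajectory satisfy the hypothesis of Lemma~\ref{stab}. Indeed, let $r=|s-t|$. For $r\le L$, use the Gaussian bound $CR\sqrt{Lr}$. For $r>L$, use \eqref{incr} and Lemma~\ref{hw}, which give $C\tau(\sqrt{L\log2r}+L)\le CKL^{3/4}r^{1/4}$.

Take $\gamma=g^1$. Then
\begin{align*}
S_k-G_k-Q[A_k^*](\gamma)={}&S_k-B_k-Q[A_k^\flat](g^0)
+\int_0^1\big(Q[A_k^\flat](g^0)-Q[A_k^\flat](g^\theta)\big)d\theta\\
&+\int_0^1\big(Q[A_k^*](g^\theta)-Q[A_k^*](g^1)\big)d\theta .
\end{align*}
Let $k\le n/2$. By Theorem~\ref{first}, \eqref{far} and Lemma~\ref{stab}, the right side has $L$-th norm at most $CKL$. Replacing $A_k^*$ by $A_k^\circ$ costs at most $C\tau L$. This proves the bound for all $k\le n/2$.

Extend both sequences by independent vectors and let $n\to\infty$. The couplings have fixed marginals, so a subsequence converges weakly to a coupling. Each $S_k-G_k-Q_k$ is a continuous function of finitely many coordinates. The bounds therefore pass to the limit by Fatou's lemma.
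\end{proof}

\section{Approximation in the Wasserstein distance}

Fix $n$ and any coupling, and put $e_k=S_k-G_k$. For random sequences write $(X,Y)_n=\frac1n\sum_{k\le n}\E\ip{X_k}{Y_k}$ and $|X|_n^2=(X,X)_n$. Thus $\Delta=|e-Q|_n$. Also write $T(x,y,z)=\ip x{T(y,z)}$.

For a symmetric function $\psi$ on $\R^3$ supported in $[1,n]^3$, put
\begin{align*}
\Phi_\psi(x)&=\sum_{i,j,l}\psi(i,j,l)\big[T(x_i,x_j,x_l)-3\cdot\Ind_{j=l}\ip{\bar T}{x_i}\big],\\
A_k^\psi(s,t)&=3[\psi(k,s,t)-\psi(k+1,s,t)].
\end{align*}
Here $\Phi_\psi(\xi)$ and $\Phi_\psi(\gamma)$ will denote the values at the two sequences of steps. Their expectations do not depend on the coupling:
\begin{equation}\label{means}
\E\Phi_\psi(\xi)=\tau^2\sum_k\psi(k,k,k),\qquad\E\Phi_\psi(\gamma)=0 .
\end{equation}
Expand $\Phi_\psi$ around $\gamma$ and sum the linear term by parts. This gives
\begin{equation}\label{taylor}
\Phi_\psi(\xi)-\Phi_\psi(\gamma)=\sum_{k=1}^n\ip{e_k}{Q[A_k^\psi](\gamma)}+\mathcal R_\psi,
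\end{equation}
where $\mathcal R_\psi=\sum_{i,j,l}\psi(i,j,l)\,T(\xi_i-\gamma_i,\ \xi_j-\gamma_j,\ \xi_l+2\gamma_l)$.

We build a truncated logarithmic potential from pieces that live on a single scale. Let $\vartheta:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,2]$ and to $1$ on $[3,\infty)$. For $r\ge2$ and $\bar v=(v_1+v_2+v_3)/3$, put
\[
\psi_r(v)=\chi\big(\delta(v)/r\big)\,\vartheta(\bar v/r)\,\vartheta\big((n-\bar v)/r\big).
\]
This function is supported in $[r,n-r]^3$. A smooth partition of unity in $\bar v/r$ splits it as $\sum_{\nu\in\mathbb Z}\psi_{r,\nu}$, with $\psi_{r,\nu}$ supported where $|\bar v-\nu r|\le r$. The derivatives of order $l\le2$ of $\psi_r$ and $\psi_{r,\nu}$ are $O(r^{-l})$.

Let $I_\nu$ be the set of $i\in\{1,\dots,n\}$ with $|i-\nu r|\le3r$. It contains every index that occurs in $\psi_{r,\nu}$ or in its differences. Each index lies in at most seven of these sets.

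\begin{lemma}\label{rem}
For $r\ge2$,
\[
\sum_\nu\E|\mathcal R_{\psi_{r,\nu}}|\le Cn\tau R^{3/2}r^{-1/4}\big(\Delta+\tau\sqrt{\log r}\big)^{3/2}.
\]
The bound remains true if each $\mathcal R_{\psi_{r,\nu}}$ is multiplied by a random variable whose $12$-th norm is at most $1$.
\end{lemma}

\begin{proof}
Fix $\nu$, and let $\tilde e_i$ be $e_i$ minus the average of $e$ over $I_\nu$. Summation by parts in $i$ and $j$ gives
\[
\mathcal R_{\psi_{r,\nu}}=\sum_{i,j\in I_\nu}T(\tilde e_i,\tilde e_j,\eta_{ij}).
\]
Here $\eta_{ij}$ is a combination of the vectors $\xi_l+2\gamma_l$, $l\in I_\nu$, with coefficients $O(r^{-2})$. The Marcinkiewicz--Zygmund inequality, applied to each sequence separately, gives $\|\eta_{ij}\|_{12}\le CRr^{-3/2}$ and $\|\tilde e_j\|_6\le CR\sqrt r$.

Apply H\"older's inequality with exponents $2,3,12,12$, and use $\|\tilde e_j\|_3\le\|\tilde e_j\|_2^{1/2}\|\tilde e_j\|_6^{1/2}$. The $\nu$-th term is then at most
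\[
C\tau R^{3/2}r^{-5/4}\sum_{i,j\in I_\nu}\|\tilde e_i\|_2\|\tilde e_j\|_2^{1/2}\le C\tau R^{3/2}r^{-1/4}\sum_{i\in I_\nu}\|\tilde e_i\|_2^{3/2}.
\]
By \eqref{incr} and Lemma~\ref{kernels}, $\|Q_i-Q_j\|_2\le C\tau\sqrt{\log r}$ for $i,j\in I_\nu$. Writing $e=(e-Q)+Q$, we get
\[
\sum_\nu\sum_{i\in I_\nu}\|\tilde e_i\|_2^2\le Cn(\Delta^2+\tau^2\log r).
\]
Jensen's inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{cost}]
Put
\[
m=R^{12},\qquad\phi=c_*\int_m^\infty\psi_r\frac{dr}r,\qquad P_k=Q[A_k^\phi](\gamma),\qquad d_k=\min(k,n+1-k).
\]
From the definition, $\phi(k,k,k)=c_*\log d_k+O(\log R)$. The matrix $A_k^\phi$ is bounded by $C/\rho_k$, and it vanishes for $\rho_k>Cd_k$.

Consider the region $Cm\le\rho_k\le d_k/C$, with $C$ large. There the factor $\chi$ varies only for $r\in[\delta,2\delta]$, where both factors $\vartheta$ equal $1$. So $\phi+c_*\log\delta$ is a function of $\bar v$ alone, with derivative $O(1/d_k)$. In this region we therefore have
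\[
A_k^\phi(s,t)=a(k,s,t)+O(\rho_k^{-2}+d_k^{-1}).
\]
With \eqref{energy} this yields
\[
2\|A_k^\phi\|_{\HS}^2=c_*\log d_k+O(\log R),\qquad\|A_k^\phi-A_k^\circ\|_{\HS}^2\le C\log R+C\log(n/d_k).
\]
The average of $\log d_k$ over $k\le n$ is $\log n+O(1)$. Hence
\begin{equation}\label{Pfacts}
|P|_n^2=c_*\tau^2\log n+O(\tau^2\log R),\qquad|P-Q|_n^2\le C\tau^2\log R .
\end{equation}

Now integrate the bound of Lemma~\ref{rem} against $dr/r$. Since $\tau\le CR^2$,
\[
\frac1n\E|\mathcal R_\phi|\le C\tau R^{3/2}m^{-1/4}(\log m)^{3/4}(\Delta+\tau)^{3/2}\le C\tau^{1/2}(\Delta+\tau)^{3/2}.
\]
Taking expectations in \eqref{taylor} and using \eqref{means}, we find
\begin{equation}\label{corr}
(e,P)_n=c_*\tau^2\log n+O\big(\tau^2\log R+\tau^{1/2}\Delta^{3/2}\big).
\end{equation}
Therefore
\[
|e|_n^2=|e-P|_n^2+2(e,P)_n-|P|_n^2=|e-P|_n^2+c_*\tau^2\log n+O\big(\tau^2\log R+\tau^{1/2}\Delta^{3/2}\big).
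\]
By \eqref{Pfacts}, $|e-P|_n=\Delta+O(\tau\sqrt{\log R})$. Young's inequality now gives the first claim. The second follows, since $\Delta\le CK$ for the coupling of Theorem~\ref{main}.
\end{proof}

\section{Approximation in distribution}\label{sec:dist}

In this section the law of $\xi$ is fixed, and constants may depend on it. We use one consequence of Lindeberg's theorem. Take finitely many forms $Q[A]/\sqrt{\log n}$ whose kernels have bounded operator norms and whose covariances converge. Then the forms are asymptotically jointly Gaussian. Indeed, every linear combination of their coordinates is a sum $\sum_i\lambda_i(N_i^2-1)$ with $\max_i|\lambda_i|\to0$. By Lemma~\ref{hw}, all moments converge as well.

\subsection{Multidimensional case}

\begin{proof}[Proof of Theorem~\ref{law}(a)]
The preceding fact and \eqref{energy} give $Q_\varkappa/\sqrt{\log n}\Rightarrow\ND(0,c_*\Gamma)$. By Theorem~\ref{cost}, the hypothesis implies $\E|e_\varkappa-Q_\varkappa|^2=\Delta^2=o(\log n)$.
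\end{proof}

\subsection{One dimensional case}

\begin{proof}[Proof of Theorem~\ref{law}(b)]
Put $\sigma_n=\tau\sqrt{c_*\log n}$, and let $(Y,N)$ be a subsequential limit in law of $(e_\varkappa,Q_\varkappa)/\sigma_n$. Then $N$ is standard normal and $\E Y^2<\infty$. We shall prove that
\begin{equation}\label{mart}
\E[Y\mid N]=N .
\end{equation}
Jensen's inequality then gives the convex order. The upper bound for $W_L(n)$ follows from Theorem~\ref{main} and the convergence of the moments of $Q_\varkappa/\sigma_n$. Optimal couplings for $W_L(n)$ therefore satisfy $|e|_n^2=O(\log n)$. The convex order and Fatou's lemma give the matching lower bound.

We have $\E Y=0$. Since $\Delta=O(\sigma_n)$, \eqref{Pfacts} and \eqref{corr} give $\E YN=1$. It remains to show that $\E[Y\operatorname{He}_q(N)]=0$ for each Hermite polynomial $\operatorname{He}_q$ with $q\ge2$.

\emph{Step 1: separation of scales.} Fix $J\ge3$. For $j=1,\dots,J$ let
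\[
\mathcal I_j=\Big[\frac{j-1}J+\frac1{J^2},\ \frac jJ-\frac1{J^2}\Big],\qquad
\phi_j=c_*\int_{\log r/\log n\in\mathcal I_j}\psi_r\frac{dr}r,\qquad
U_k^j(x)=\frac{Q[A_k^{\phi_j}](x)}{\sigma_n}.
\]
Let $[r_0,r_1]$ be the range of $r$ in $\phi_j$. If $d_k\ge n/\log n$ and $n$ is large, then
\[
A_k^{\phi_j}=a(k,\cdot,\cdot)\,[\chi(\delta/r_1)-\chi(\delta/r_0)]+O(\rho_k^{-2}).
\]
So, uniformly over such $k$, the vector $(U_k^1(\gamma),\dots,U_k^J(\gamma),Q_k/\sigma_n)$ converges with all moments. Its limit consists of the increments of a Brownian motion over $\mathcal I_1,\dots,\mathcal I_J$ and $[0,1]$.

In this limit, $q!\sum_{j_1<\dots<j_q}U^{j_1}\cdots U^{j_q}$ is the multiple Wiener integral of the indicator of a subset of $[0,1]^q$. The measure of that subset tends to $1$ as $J\to\infty$, so the integral tends to $\operatorname{He}_q(N)$ in $L^2$. It therefore suffices to prove that $\E[e_\varkappa U_\varkappa^{j_1}(\gamma)\cdots U_\varkappa^{j_q}(\gamma)]=o(\sigma_n)$ for fixed $J$ and $j_1<\dots<j_q$.

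Put $\Psi_k=U_k^{j_2}\cdots U_k^{j_q}$. After integration against $dr/r$, the required estimate follows from
\begin{equation}\label{goal}
\sum_\nu\sum_{k\in I_\nu}\E\big[e_k\,Q[A_k^{\psi_{r,\nu}}](\gamma)\,\Psi_k(\gamma)\big]=o(n),
\end{equation}
uniformly over the scales $r$ in $\phi_{j_1}$. Let $M$ be the smallest scale in $\phi_{j_2}$. Both $1/r$ and $r/M$ are at most $n^{-1/J^2}$.

\emph{Step 2: moment bounds.} The matrices in $\Psi_k$ are $O((M+\rho_k)^{-1})$, and their unit differences in $k,s,t$ are $O((M+\rho_k)^{-2})$. Write $\Phi_\nu=\Phi_{\psi_{r,\nu}}$. Let $x$ have independent coordinates, each distributed as $\xi$ or $\gamma_1$, except that one coordinate may be zero. The standard moment inequalities for polynomials of fixed degree in independent variables give, for every fixed $L$ and every $l\ge0$,
\begin{equation}\label{derivs}
\|\partial_i^l\Phi_\nu(x)\|_L\le Cr^{(3-l)/2},\qquad\|\partial_i^l\Psi_k(x)\|_L\le C(M+|i-k|)^{-l/2}.
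\end{equation}
The cubic $\Phi_\nu$ depends only on the coordinates in $I_\nu$.

\emph{Step 3: removal of the coupling.} Pick $k_\nu\in I_\nu$ for each nonzero $\psi_{r,\nu}$. We make three changes in the left side of \eqref{goal}.

First replace $\Psi_k(\gamma)$ by $\Psi_{k_\nu}(\gamma)$. By Lemma~\ref{hw}, every fixed moment norm of their difference is $O(r/M)$. The total cost is $O(n|e|_n\,r/M)$.

Next use \eqref{taylor} to replace $\sum_ke_kQ[A_k^{\psi_{r,\nu}}](\gamma)$ by $\Phi_\nu(\xi)-\Phi_\nu(\gamma)$. By Lemma~\ref{rem}, the total cost is $O(nr^{-1/4}\log n)$.

Finally replace $\Phi_\nu(\xi)\Psi_{k_\nu}(\gamma)$ by $\Phi_\nu(\xi)\Psi_{k_\nu}(\xi)$, one factor of $\Psi$ at a time. Summation by parts as in \eqref{abel}, without subtracting $e_k$, bounds the total cost by
\[
Cr^{3/2}\sum_\nu\sum_{s\le n}\|e_s\|_2\,(M+|s-k_\nu|)^{-3/2}\le Cn|e|_n(r/M)^{1/2}.
\]
All three costs are $o(n)$. We are left with
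\[
\sum_\nu\big[\E(\Phi_\nu\Psi_{k_\nu})(\xi)-\E(\Phi_\nu\Psi_{k_\nu})(\gamma)\big],
\]
which does not depend on the coupling.

\emph{Step 4: Lindeberg's argument.} Take the two sequences independent, and put $x^i=(\xi_1,\dots,\xi_{i-1},0,\gamma_{i+1},\dots,\gamma_n)$. The $\nu$-th term above is the finite sum
\[
\sum_i\sum_{l\ge3}\frac{\E\xi^l-\E\gamma_1^l}{l!}\ \E\,\partial_i^l(\Phi_\nu\Psi_{k_\nu})(x^i).
\]
By \eqref{derivs}, the terms in which some derivative falls on $\Psi_{k_\nu}$ add up to $O(r(r/M)^{1/2})$. The other terms are bounded by $C\sum_{i\in I_\nu}|\E\Psi_{k_\nu}(x^i)|$.

The same replacement argument gives $\E\Psi_{k_\nu}(x^i)=\E\Psi_{k_\nu}(\gamma)+O(M^{-1/2})$. The last expectation is bounded. By Step 1 it tends to zero uniformly over $d_{k_\nu}\ge n/\log n$, because the limit is the mean of a nonempty product of independent centered variables. Summing over the $O(n/r)$ values of $\nu$ proves \eqref{goal}, and hence \eqref{mart}.
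\end{proof}

\section{Examples}

The simulations in \cite{BSD} use independent symmetric Bernoulli coordinates. For simple random walk, Corollary~\ref{iff} gives a coupling with $\P(|S_k-G_k|>t)\le2e^{-ct}$ for all $k$ and $t$. Applying it to each coordinate gives $\sup_k\E|S_k-G_k|^2\le Cp$ in that model.

Any bias changes the order of the error. If the coordinates are independent standardized Bernoulli variables with parameter $\theta$, then
\[
W_2^2(n)=\frac{p\,(1-2\theta)^2}{12\sqrt3\,\pi\,\theta(1-\theta)}\log n+O_\theta(p).
\]
For the compensated unit Poisson process at integer times, $W_2^2(n)=\log n/(12\sqrt3\,\pi)+O(1)$.

The lattice example of Zhai \cite{Zhai} shows that the scale $K$ is nearly optimal. Let $\xi$ be uniform on the $2p$ vectors $\pm\sqrt p\,u_j$. Then $Q_k=0$, and \eqref{ass} holds with $R=2\sqrt p$. Since $S_k\in\sqrt p\,\mathbb Z^p$, every coupling has $\liminf_k\E|S_k-G_k|^2\ge p^2/12$. So $K=R^2\log R$ in Theorems~\ref{main} and~\ref{cost} cannot be improved by more than the factor $\log R$.

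\end{document}
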